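# Ground-state Preparation under the Quantum Lovász Local Lemma is Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum Lovász local lemma guarantees that local projectors of small rank and limited overlap have a common zero-energy state. Such a state can be prepared efficiently if the projectors commute, or if every subfamily of them has an inverse polynomial spectral gap. This paper shows that the lemma is not constructive in general. For rank-one projectors on $k$ qubits, each overlapping fewer than $2^k/e$ projectors, it is NP-hard to prepare a state with inverse polynomial overlap with the ground space. Under Shearer's condition with constant slack, it is hard even to reach energy $n^{1-\gamma}$ on $n$ qubits when the gap is promised to be at least $n^{-\gamma}$, for any $\gamma>0$. The second result assumes the quantum security of learning with errors and the subexponential quantum security of indistinguishability obfuscation and of an injective pseudorandom generator.

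## 1 Introduction

Preparing a state that satisfies a list of local constraints is a basic task in quantum state engineering. The constraints are projectors $\Pi_i$, and the targets are the zero-energy states of $H=\sum_i\Pi_i$. Deciding whether a target exists is the quantum satisfiability problem [7]. When one exists, a dissipative process converges to the set of targets [24], although it may do so very slowly.

The quantum Lovász local lemma of Ambainis, Kempe and Sattath [2] gives a sufficient condition for existence in terms of ranks and overlaps. It was extended to Shearer's condition [23] in [21]. For classical constraints both conditions come with an efficient algorithm [16,14], and the question of a quantum counterpart was raised in [2]. Commuting projectors were treated in [20,22], where the general case was left open. Running times that depend on the spectral gap of $H$ were considered in [9]. The strongest general result is due to Gilyén and Sattath [12]. Their algorithm works under Shearer's condition, but its cost is polynomial in the inverse of the *uniform gap*, the least gap of all the partial sums of $H$.

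In this paper we answer the question in the negative. Theorem 9 shows that under the symmetric Lovász condition, preparing a ground state is NP-hard. Some assumption on the spectrum is therefore necessary, unless $\mathsf{NP}\subseteq\mathsf{BQP}$. Theorem 15 shows, from cryptographic assumptions, that under Shearer's condition it does not help to promise a gap for $H$ itself, or to ask only for low energy. In particular, the uniform gap in [12] cannot be replaced by the gap.

The difficulty is that the local lemma produces a very large ground space, and all of its states must be hard to prepare. Classically, sampling a solution can be hard in the local lemma regime although finding one is easy [5]. We make finding as hard as coherent sampling [1]. One family of projectors forces a weighted superposition over ways of resampling an initial configuration. Each of these projectors removes exactly as many dimensions as are added to record its resampling. This leaves room for further projectors, which exclude the initial configurations whose superposition would be trivial.

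The paper is organised as follows. Section 2 fixes the notation, and Section 3 introduces the resampling projectors. Section 4 treats the symmetric condition and Section 5 treats Shearer's condition. Section 6 concludes. The longer proofs are collected in the Appendix, Section 7.

## 2 Notations and preliminaries

### 2.1 Instances and local lemma conditions

A *register* is a finite-dimensional Hilbert space with a fixed basis. An *instance* is a family of nonzero projectors $\Pi_i$ with rational entries, each acting on a specified set of registers, its *support*. Every register belongs to some support. The *relative rank* $p_i$ is the rank of $\Pi_i$ divided by the dimension of the space on which it acts. Two projectors are *adjacent* if their supports meet, and $\Gamma(i)$ is the set of $j\ne i$ adjacent to $i$.

The *ground space* is the kernel of $H=\sum_i\Pi_i$, and the *gap* is the least positive eigenvalue of $H$. In a *$k$-QSAT instance* each projector has rank one on exactly $k$ qubits. A family of instances is *bounded* if the register dimensions, the support sizes and the numbers $|\Gamma(i)|$ are bounded by constants.

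We use two conditions.

**Condition LL.** For every $i$, $\ \sigma_i:=p_i+\sum_{j\in\Gamma(i)}p_j<1/e$.

**Condition SH($\delta$).** For every set $S$ of projectors,
$$Z(S):=\sum_{I}\ \prod_{i\in I}\bigl(-(1+\delta)p_i\bigr)>0,$$
where $I$ ranges over the subsets of $S$ with no two adjacent members.

For $k$-QSAT, Condition LL is the symmetric Lovász condition: each projector overlaps fewer than $2^k/e$ projectors, itself included. Condition SH($\delta$) is Shearer's condition with slack $\delta$.

**Proposition 1** ([2,21]). *A $k$-QSAT instance that satisfies Condition LL, or Condition SH($\delta$) for some $\delta\ge0$, has a nonzero ground space.*

The next lemma lets us work with registers of any fixed dimension.

**Lemma 2.** *A bounded family satisfying LL (respectively SH($\delta$), $\delta>0$) can be converted efficiently into a bounded family of $k$-QSAT instances satisfying LL (respectively SH($\delta/2$)). After an efficient relabelling of basis states, the new Hamiltonian is $(H\otimes 1)\oplus H'$ with $H'\ge1$. The number of qubits is linear in the number of registers. All constants depend only on $\delta$ and the bounds of the family.*

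### 2.2 Landscapes

Gaps will be estimated by passing repeatedly from a weighted graph to a smaller one towards which it drifts.

**Definition 3.** A *landscape* $X$ is a finite graph with positive vertex weights $\pi$. Put
$$\mathcal E(f)=\sum_{\{x,y\}\text{ edge}}\min(\pi(x),\pi(y))\,|f(x)-f(y)|^2 .$$
The *relaxation time* $\tau(X)$ is the least $\tau\in[0,\infty]$ such that $\min_c\sum_x\pi(x)|f(x)-c|^2\le\tau\,\mathcal E(f)$ for all $f$.

**Definition 4.** Let $Y$ be a landscape whose vertices are vertices of $X$ and whose weights are proportional to those in $X$. Its edges need not be edges of $X$. Suppose that we choose paths in $X$ as follows:

- for each $x\notin Y$, a path from $x$ to some vertex $d(x)$, carrying load $\pi(x)$;
- for each edge $\{y,y'\}$ of $Y$, a path from $y$ to $y'$, carrying load $\min(\pi(y),\pi(y'))$.

We call $Y$ a *$(T,\eta)$-core* of $X$ if this can be done with paths of length at most $T$ so that, for every vertex $z$, the total load through $z$ is at most $T\pi(z)$ and
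$$\sum_{x:\,d(x)=z}\pi(x)\le\eta\,\pi(z).\tag{1}$$

**Lemma 5.** *If $Y$ is a $(T,\eta)$-core of $X$ and $\eta\le1/4$, then $\pi(X\setminus Y)\le\eta\,\pi(X)$ and $\tau(X)\le T^2(2\tau(Y)+4)$.*

*Proof.* Summing (1) gives the first claim. For the second we use the path comparison method [10]. By Cauchy–Schwarz, the sum over all paths of the load times $|f(\text{start})-f(\text{end})|^2$ is at most $T^2\mathcal E(f)$. After subtracting a constant from $f$ we therefore have $\sum_Y\pi|f|^2\le\tau(Y)T^2\mathcal E(f)$. By (1), we also have $\sum_{X\setminus Y}\pi|f|^2\le2\eta\sum_X\pi|f|^2+2T^2\mathcal E(f)$. Add the two inequalities. ∎

## 3 Reaction systems

Let $G$ be a graph with $N$ vertices and all degrees between $1$ and $\Delta$. Fix integers $\lambda\ge1$, $q\ge2$, $W\ge1$ and rational vertex weights $f_v\ge1$.

Each edge of $G$ receives a *cell* of $\lambda q$ *sites*. A site is a register with basis $\{0,\dots,q-1\}$, and it is *occupied* when it holds $0$. A *part* is a subset of a cell with between $1$ and $2\lambda$ sites. There are two kinds of *reactions*.

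- An *idle reaction* is a single part $U$. Its weight is $w_r=W^{|U|^2}$.
- A *vertex reaction* is a vertex $v$ together with one part in the cell of each edge at $v$. Its weight is $w_r=f_vW^{\sum|U|^2}$, the sum being over its parts.

Let $S_r$ be the union of the parts of $r$. We say that $r$ *meets* the cells containing its parts.

Each reaction has its own register, with basis $\{1,\dots,q-1\}^{S_r}\cup\{\star\}$. It stores fresh values for the sites, like the resampling table of [16]. The reaction is *fired* when this register holds $\star$. The projector $\Pi_r$ acts on $S_r$ and this register, and its range is spanned by the orthogonal vectors
$$|y,\star\rangle-w_r|0,y\rangle\quad(y\text{ has no zero entry}),\qquad |y,\star\rangle\quad(y\text{ has a zero entry}).\tag{2}$$
Here $y$ ranges over the $q^{|S_r|}$ values of the sites. Hence
$$p_r=\frac1{(q-1)^{|S_r|}+1}.\tag{3}$$
The key property is that $p_r$ equals the probability that $r$ is fired in a uniformly random basis state, whatever the weights.

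The sum of $(q-1)^{-|U|}$ over all subsets $U$ of a cell is at most $e^{2\lambda}$. So, with $C=6e^{2\lambda\Delta}$, every cell $\Lambda$ and every site $u$ satisfy
$$\sum_{r\text{ meets }\Lambda}p_r\le C,\qquad\sum_{r:\,u\in S_r}p_r\le C/q.\tag{4}$$

A basis state is *proper* if the set of occupied sites and the sets $S_r$ of its fired reactions are pairwise disjoint. A *root* is a basis state with no fired reaction. A *packing* of a root $t$ is a set $M$ of reactions whose sets $S_r$ are disjoint and occupied in $t$. Firing them, that is, replacing $(0,y)$ by $(y,\star)$ for each, gives a proper state $|t,M\rangle$. Every proper state arises exactly once in this way. Put $w(M)=\prod_{r\in M}w_r$.

For a given root, let $U_\Lambda$ be the set of occupied sites of the cell $\Lambda$. The cell is *good* if $1\le|U_\Lambda|\le2\lambda$, and *bad* otherwise.

**Example 6.** Take one site with $q=2$ and one reaction. The kernel of $\Pi_r$ is spanned by $|1,1\rangle$ and $|0,1\rangle+w_r|1,\star\rangle$, one vector for each root. The occupied root forces a superposition. The empty root does not, so further constraints will be needed to exclude it.

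**Lemma 7.** *Let $H_R=\sum_r\Pi_r$, let $m_R$ be the number of reactions, and let $\bar w=\max_r w_r$.*

*(i) The span of the improper states is invariant, and on it $H_R\ge1/(7m_R\bar w^2)$.*

*(ii) For each root $t$, the span of the states $|t,M\rangle$ is invariant, and on it*
$$\langle\psi,H_R\psi\rangle=\sum_{M,\ r\in M}\frac{|\psi(M)-w_r\psi(M\setminus r)|^2}{1+w_r^2}.\tag{5}$$

*In particular, $\ker H_R$ is spanned by the vectors $\Phi_t=\sum_Mw(M)|t,M\rangle$.*

## 4 Hardness under the symmetric condition

When $W$ is large, a heavy packing uses each good cell as a single part, and its vertex reactions then form an independent set of $G$. We must force most cells to be good without violating Condition LL.

**Lemma 8.** *For all $\Delta$ and $\lambda$ there are $q$ and $h$ with the following property. From any reaction system with these parameters one can efficiently compute an instance on its registers and $O(N)$ further registers, such that:*

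*(i) the instances satisfy Condition LL and form a bounded family, with all bounds independent of the weights;*

*(ii) every ground state has the form $\sum_t\Phi_t\otimes\varphi_t$, where only roots with at most $5\Delta N/\lambda+h$ bad cells occur.*

This leads to our first main result.

**Theorem 9.** *There is a constant $k$ with the following property. Suppose that for some $c$ a polynomial-time quantum algorithm, given any $k$-QSAT instance on $n$ qubits satisfying Condition LL, outputs a state $\rho$ with $\operatorname{Tr}(P\rho)\ge n^{-c}$, where $P$ is the projector onto the ground space. Then $\mathsf{NP}\subseteq\mathsf{BQP}$. This holds even if the projectors are drawn from a fixed finite list.*

**Remark 10.** For commuting projectors under the same condition, the algorithms of [20,22] output an exact ground state. Theorem 9 rules out this guarantee for general projectors. It makes no claim about the gap, and so leaves open whether low energy can be reached. The next section addresses that question.

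## 5 Hardness under Shearer's condition

### 5.1 Guarded reaction systems

Shearer's condition allows us to exclude every bad cell. The *guard* of a cell $\Lambda$ is a diagonal projector on the sites of $\Lambda$ and the registers of the reactions meeting $\Lambda$. It projects onto the basis states in which none of these reactions is fired and the number of occupied sites of $\Lambda$ is $0$ or exceeds $2\lambda$. The *guarded system* consists of all the $\Pi_r$ and all the guards.

**Lemma 11.** *Let $\lambda=32\Delta$ and let $q$ be large enough in terms of $\Delta$. Then every guarded system satisfies Condition SH($1/q$).*

Fix these parameters. Let $\mathcal I$ be the landscape of independent sets of $G$, with weights $\prod_{v\in I}f_v^2$, in which two sets are adjacent if they differ in one vertex. The packings of a root form a landscape in the same way, with weights $w(M)^2$.

Suppose that all cells of the root are good. A packing is *complete* if every $U_\Lambda$ is one of its parts. Complete packings correspond bijectively to independent sets, through their vertex reactions.

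**Lemma 12.** *Let $f_v\le K$ for all $v$, and let $0<\eta\le1/4$. There are efficiently computable $W$ and $T$, polynomial in $N$, $K$ and $1/\eta$, such that:*

*(i) the ground space of the guarded system is spanned by the $\Phi_t$ for which all cells are good;*

*(ii) for each such $t$, $\mathcal I$ is a $(T,\eta)$-core of the landscape of packings;*

*(iii) the gap is at least $1/\bigl(T(1+\tau(\mathcal I))\bigr)$.*

### 5.2 Uniform superpositions

A *scanner* is a deterministic program that reads $x\in\{0,1\}^\ell$, $\ell\ge2$, in $L$ steps. It has at most $c_0$ states, and each step updates the state using at most $c_0$ prescribed bits. Each bit is read at most $c_0$ times. Here $c_0$ is an absolute constant, large enough for the construction in Section 7.8.

The accepted set $\Omega$ is a landscape with unit weights, in which strings differing in one bit are adjacent. Let $|\Omega\rangle$ be the uniform superposition over $\Omega$.

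**Lemma 13.** *Given a scanner, a string $a\in\Omega$ and $0<\eta\le1/4$, one can compute a graph $G$, with degrees between $1$ and an absolute constant $\Delta$, and weights $1\le f_v\le K$, such that:*

*(i) there is an injection $\Omega\to\mathcal I$, efficiently computable and invertible, whose image consists of sets of equal weight and carries at least a fraction $1-4\eta$ of the total weight;*

*(ii) $\tau(\mathcal I)\le T(1+\tau(\Omega))$.*

*The running time, $K$ and $T$ are polynomial in $L$, $\ell$ and $1/\eta$.*

We now state the cryptographic hypothesis.

**Assumption C.** For some constant $c>0$ the following hold.

(a) *Learning with errors* [18]. In dimension $\nu$ there are a power of two $Q\le2^{\mathrm{poly}(\nu)}$ and an error distribution on the integers in $[-B,B]$, with $Q/B\ge2^{\nu^c}$, that have the following property. Put $m=2(\nu+1)\log_2Q$. Append to a uniform matrix $A_0\in\mathbb Z_Q^{\nu\times m}$ the row $s_0^TA_0+\epsilon^T$, where $s_0$ is uniform and $\epsilon$ consists of independent errors. Then polynomial-size quantum circuits cannot distinguish the result from a uniform matrix.

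(b) There exist a perfectly correct indistinguishability obfuscator for classical circuits, and an injective length-doubling pseudorandom generator. At security parameter $\kappa$, quantum circuits of size $2^{\kappa^c}$ have advantage at most $2^{-\kappa^c}$ against each of them.

Recall that such an obfuscator preserves the function of a circuit and makes equivalent circuits of equal size indistinguishable.

**Lemma 14.** *Under Assumption C, no quantum algorithm can, given a scanner, a string $a\in\Omega$ and a number $\tau\ge\tau(\Omega)$, prepare $|\Omega\rangle$ within trace distance $1/(100\ell)$ in time polynomial in $L$, $\ell$ and $\tau$.*

Related problems on superpositions over rapidly mixing components were studied in [1,15].

### 5.3 Low-energy states

Combining the lemmas gives our second main result.

**Theorem 15.** *There are constants $k$ and $\delta>0$, and a bounded family of $k$-QSAT instances satisfying Condition SH($\delta$), with the following property. Under Assumption C, for every $\gamma>0$, no polynomial-time quantum algorithm outputs a state $\rho$ with*
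$$\operatorname{Tr}(H\rho)\le n^{1-\gamma}$$
*on all instances of the family that have $n$ qubits and gap at least $n^{-\gamma}$.*

*Proof.* Suppose that such an algorithm exists. Given an input as in Lemma 14, put $\eta=(600\ell)^{-2}$ and apply Lemmas 13, 11, 12 and 2. We obtain a $k$-QSAT instance on $n_0$ qubits that satisfies SH($\delta$) with $\delta=1/(2q)$. Its gap is at least a known number $g$, and both $n_0$ and $1/g$ are polynomial in $L$, $\ell$ and $\tau$.

Take $n/n_0$ disjoint copies, where $n$ is polynomially bounded and $n^\gamma\ge n_0/(\eta g)$. The union satisfies SH($\delta$) and has gap at least $g\ge n^{-\gamma}$. Run the algorithm and keep a random copy. Its energy is at most $n_0n^{-\gamma}\le\eta g$, so it is within trace distance $\sqrt\eta$ of a state supported on the ground space.

Now test whether the basis state is some $|t,M\rangle$ with $M$ complete and encoding a string $x\in\Omega$. If so, map it reversibly to $|t\rangle|x\rangle$ and keep only $x$. By Lemmas 5, 12 and 13, each $\Phi_t$ in the ground space passes with probability at least $1-5\eta$, and then becomes a multiple of $|t\rangle|\Omega\rangle$. The output is therefore within trace distance $\sqrt\eta+5\eta\le1/(100\ell)$ of $|\Omega\rangle$. This contradicts Lemma 14. ∎

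**Remark 16.** With a known inverse polynomial gap, phase estimation and repetition turn inverse polynomial overlap with the ground space into low energy. Hence such an overlap is also hard to achieve on these instances. Theorems 9 and 15 apply in particular to every efficiently simulable dissipative process with an efficiently preparable initial state, including that of [24].

## 6 Conclusion

The quantum local lemma guarantees states that, under the stated assumptions, cannot be prepared efficiently. Under the symmetric condition, reaching the ground space is NP-hard. Under Shearer's condition, hardness persists with an inverse polynomial gap and a nearly extensive energy tolerance.

Our constants $k$ are large and our slack is small, and some cases remain open. Theorem 15 is proved only under Shearer's condition, so low energy might still be attainable under Condition LL. Theorem 9 does not cover arbitrarily large slack, or the stronger hypothesis that each qubit lies in at most $2^k/(ek)$ projectors.

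## 7 Appendix

### 7.1 Proof of Lemma 2

Replace a register of dimension $d$ by $j$ qubits. Division with remainder identifies their space with $(\mathbb C^d\otimes\mathbb C^{\lfloor2^j/d\rfloor})\oplus R$, where $\dim R<d$. Let the new $\Pi_i$ act as $\Pi_i\otimes1$ when all its registers are in the first summand, and as the identity otherwise. The Hamiltonian then has the stated form, adjacency is unchanged, and $p_i$ grows by $O(2^{-j})$.

In a bounded family, $p_i$ and $\sigma_i$ take finitely many values. So a large constant $j$ preserves LL and keeps the growth of each $p_i$ below a factor $(1+\delta)/(1+\delta/2)$. Since $Z$ is multilinear, its value at smaller relative ranks is a convex combination of the original values $Z(S)$. Hence SH($\delta/2$) holds.

Finally, pad all supports to $k$ qubits with private qubits, and split $\Pi_i$ into $2^kp_i$ orthogonal rational projectors of rank one. This preserves $\sigma_i$. The pieces of $\Pi_i$ are mutually adjacent and have the same other neighbours. So each new value of $Z$ is an old value at smaller or equal relative ranks, and is positive. ∎

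### 7.2 Proof of Lemma 7

For each site, count one if it is occupied and one for each fired reaction containing it. Firing preserves these counts, and on proper states it preserves the root. This gives the invariance claims. The vectors of the second kind in (2) are improper, which gives (5).

Call a state *blocked* if some fired reaction has an occupied site. The projector onto the blocked states is at most $H_R$. An improper state $z$ that is not blocked has two fired reactions with a common site. Undoing one of them, say $r$, gives a blocked state $z'$, and
$$|\psi(z)|^2\le2w_r^2|\psi(z')|^2+2|\psi(z)-w_r\psi(z')|^2 .$$
Each $z'$ arises from at most $m_R$ states $z$. Summing gives
$$\|\psi\|^2\le\bigl(1+2m_R\bar w^2+2(1+\bar w^2)\bigr)\langle\psi,H_R\psi\rangle,$$
which implies (i). ∎

### 7.3 Proof of Lemma 8

We first build two classical gadgets from trees of the kind used by Shearer [23].

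Fix a small rational $p_0$. A *wire of strength $\rho$* is a register in which a fraction $\rho p_0$ of the basis states is marked. A *gate* is the diagonal projector onto the event that its output wire is marked and all its input wires are unmarked. A gate with $\lceil a/p_0\rceil$ inputs of strength $\rho$ and an output of strength at most $e^{a\rho}$ has relative rank at most $p_0$. So does a gate with no inputs and an output of strength $1$.

**Amplification.** *For every $\varepsilon\in(0,1)$ there is $m(\varepsilon)>0$ with the following property. Let $\Pi$ have relative rank $p\le m(\varepsilon)$, and let $b\in[0,1]$. Using new registers, one can add gates and replace $\Pi$ by a projector $\Pi'$ of relative rank at most $\min(p,\,pe^{-b+\varepsilon})$, so that all ground states are still annihilated by $\Pi$. Every new gate has $\sigma<1/e$, and the gates adjacent to $\Pi'$ have total relative rank at most $b/e$.*

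To see this, choose a rational $\rho<e$ with $\rho/e\ge1-\varepsilon/2$. The iterates of $x\mapsto e^{x/e}$ starting from $1$ increase to $e$. By continuity, there are $a<1/e$ and positive rationals $1=\rho_0,\dots,\rho_j=\rho$ with $\rho_{i+1}\le e^{a\rho_i}$. Put $m(\varepsilon)=(1/e-a)/2$, and take $p_0$ with $3p_0<m(\varepsilon)$ and $ep_0\le\varepsilon/2$.

A tree of gates with these strengths, whose leaves have no inputs, forces its final wire to be unmarked. Take $\lfloor b/(ep_0)\rfloor$ such trees. Let $\Pi'$ be $\Pi$ tensored with the projector onto the event that all their final wires are unmarked. This multiplies the relative rank by at most $\exp(-\rho b/e+\rho p_0)\le e^{-b+\varepsilon}$. Each gate has $\sigma\le a+2p_0+m(\varepsilon)<1/e$.

**Refutation.** *For every rational $\rho>e$ and every sufficiently small $p_0$, there is a tree of gates with finitely many input wires of strength $\rho$ that cannot be satisfied when all these inputs are unmarked. Its gates have $\sigma<1/e$, even if each input wire also lies in one further projector of relative rank at most $p_0$.*

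Indeed, choose $a<1/e$ with $a\rho\ge1$ and $e^{a\rho}>\rho$. The function $e^{ax}/x$ is nondecreasing for $x\ge\rho$. So there are increasing rationals $\rho=\rho_0,\dots,\rho_j=1/p_0$ with $\rho_{i+1}\le e^{a\rho_i}$. In the corresponding tree the final wire is entirely marked, while unmarked inputs force it to be unmarked. Each gate has $\sigma\le a+3p_0<1/e$.

**Parameters.** Put $\theta=1/(\lambda(4C+2))$. Choose $q\ge\max(8,\lambda)$ so that
$$1/q\le m(\theta/2),\qquad 2\lambda\Delta C/q<\theta/(4e).$$
Write $\phi=1/q$ and $\zeta=\phi/\lambda\le1/8$. Choose a rational $\rho\in(e,e^{1+4\zeta}]$. Choose $p_0$ small enough for a refutation tree, and so that $p_0<\theta\phi/(2e)$ and $e^{-1-\zeta}+2p_0<1/e$. Let $N_0$ be the number of inputs of this tree. The integer $h$ will be chosen last.

Divide the cells into *windows* of $h$ cells, ignoring a remainder of fewer than $h$. Each window receives a refutation tree. Each input of the tree receives a *collector*. Each collector receives its own *sensor* for every unordered pair of distinct sites lying in one cell of the window.

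**Reactions.** Amplify each $\Pi_r$ with $b=1-\theta/2$ and $\varepsilon=\theta/2$. Its relative rank becomes at most $e^{\theta-1}p_r\le(1+2\theta)p_r/e$.

**Sensors.** Let $o_u\in\{0,1\}$ indicate that $u$ is occupied, and put
$$g_{uv}=1+\frac{(o_u-\phi)(o_v-\phi)}{\phi}\in(0,q],\qquad \xi=\frac{1-2\zeta}{h\binom{\lambda q}2}.$$
A sensor for $\{u,v\}$ acts on $u$, $v$, the registers of the reactions containing $u$ or $v$, and a new output register. It is the diagonal projector onto the event that none of these reactions is fired and the output lies in an initial segment of relative size $\xi g_{uv}$.

Let $\mu\le2C\phi$ be the sum of $p_r$ over these reactions. The mean of $g_{uv}$ is $1$, so by (3) the sensor has relative rank at most $\xi e^{-\mu}$. Amplify it with $b=1-(1+2\theta)\mu-\theta\phi$ and $\varepsilon=\theta\phi$. Its relative rank becomes at most
$$\xi\exp(-1+2\theta\mu+2\theta\phi)\le\xi e^{-1+\zeta}.\tag{6}$$

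**Collectors.** Let $D$ be the joint dimension of the output registers of the collector's sensors. Let $\Theta$ project onto the row space of a Vandermonde matrix with $D$ distinct integer nodes and $\lfloor De^{-1-4\zeta}\rfloor$ rows. No nonzero vector in $\ker\Theta$ is supported on $De^{-1-4\zeta}$ or fewer basis states. (Subspaces in general position also underlie the tightness theorem of [13].) The collector is $\Theta$ tensored with the projector onto the marked states of its input wire of the refutation tree. Its relative rank is at most $p_0$.

**Condition LL.** The sensors of one cell have total relative rank at most $N_0/h$. A reaction or a sensor is adjacent to sensors of at most $2\Delta$ cells. Choose $h$ so that
$$2\Delta N_0/h<\theta\phi/(2e),\qquad \xi q\le1,\qquad \xi\le m(\theta\phi).$$
The gates have already been checked. For the other projectors, (4) and (6) give

$$\begin{aligned}
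\text{reaction:}\quad&\sigma\le\frac{1-\theta/2}{e}+\frac{2\lambda\Delta C}{q}+\frac{2\Delta N_0}{h}<\frac1e,\\
\text{sensor:}\quad&\sigma\le\frac{1-(1+2\theta)\mu-\theta\phi}{e}+\frac{(1+2\theta)\mu}{e}+\frac{2\Delta N_0}{h}+p_0<\frac1e,\\
\text{collector:}\quad&\sigma\le(1-2\zeta)e^{-1+\zeta}+2p_0<\frac1e .
\end{aligned}$$

All sizes depend only on $\Delta$ and $\lambda$, which proves (i).

**Ground states.** A ground state is annihilated by the original $\Pi_r$ and the original sensors. By Lemma 7 it has the form $\sum_t\Phi_t\otimes\varphi_t$. Sensors, collectors and gates are diagonal on the registers of the reaction system, so each of them annihilates $|t\rangle\otimes\varphi_t$.

Suppose that some window contains at least $10h/\lambda$ bad cells of $t$. In a cell with $j$ occupied sites, the sum over ordered pairs satisfies
$$\sum_{u\ne v}(o_u-\phi)(o_v-\phi)\ge(j-\lambda)^2-j-1=(j-\lambda)(j-\lambda-1)-\lambda-1 .$$
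This is always at least $-\lambda-1$, and it is at least $\lambda^2-1$ for a bad cell. Its average over the window is therefore at least $8\lambda$, and the average of $g_{uv}$ is at least $1+8\zeta$.

For each collector of the window, the fraction of output values allowed by its sensors is thus
$$\prod(1-\xi g_{uv})\le e^{-(1-2\zeta)(1+8\zeta)}\le e^{-1-4\zeta}.$$
By the choice of $\Theta$, the component of $\varphi_t$ in which the collector's wire is marked vanishes. All inputs of the refutation tree are then unmarked, so $\varphi_t=0$. There are at most $\Delta N/2$ cells, and (ii) follows. ∎

### 7.4 Proof of Theorem 9

By [17,3], there are $\Delta$ and $\varepsilon_0>0$ such that it is NP-hard to find an independent set of size at least $\alpha(G)-\varepsilon_0N$ in graphs with degrees between $1$ and $\Delta$. Here $\alpha(G)$ is the maximum size.

Take $\lambda\ge80\Delta/\varepsilon_0$ and $f_v=W$, and apply Lemmas 8 and 2. For large $N$, every root occurring in a ground state has at most $b=\varepsilon_0N/8$ bad cells. The number of qubits is $n=O(N)$, with a constant independent of $W$.

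We have $w(M)=W^{s(M)}$, where $s(M)$ is the number of vertex reactions in $M$ plus the sum of $|U|^2$ over the parts in $M$. Call $|t,M\rangle$ *useful* if $t$ has at most $b$ bad cells and $s(M)$ is within $\varepsilon_0N/2$ of its maximum over the packings of $t$.

There are at most $2^n$ packings. So measuring a ground state fails to give a useful outcome with probability at most $2^nW^{-\varepsilon_0N}$, which is at most $4^{-n}$ for a large constant $W$. If $P_u$ projects onto the useful outcomes, this says that $\|P(1-P_u)\|\le2^{-n}$. Hence
$$\operatorname{Tr}(P\rho)\le2\operatorname{Tr}(P_u\rho)+2\cdot4^{-n},$$
and polynomially many runs of the algorithm produce a useful outcome with high probability.

It remains to decode it. Let $V'$ be the set of vertices all of whose cells are good. At most $2b$ vertices lie outside $V'$, so a maximum independent set $I^*$ within $V'$ has size at least $\alpha(G)-2b$. Form a packing $M'$ as follows:

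- keep the reactions of $M$ that meet only bad cells;
- turn each other part of $M$ lying in a bad cell into an idle reaction;
- cover each good cell by the single part $U_\Lambda$, using the reactions of the vertices of $I^*$ and idle reactions.

Let $a$ be the number of vertex reactions of $M$ that meet a good cell. For a good cell, let $d_\Lambda$ be $|U_\Lambda|^2$ minus the sum of $|U|^2$ over the parts of $M$ in $\Lambda$. Then
$$|I^*|-a+\sum_{\Lambda\text{ good}}d_\Lambda=s(M')-s(M)\le\varepsilon_0N/2 .$$

If $\Lambda$ contains $j$ parts, then $d_\Lambda\ge\max(j-1,0)$. Go through the good cells, and in each discard all but one of the remaining vertex reactions that meet it. At least $|I^*|-\varepsilon_0N/2$ of the $a$ reactions survive. No two share a good cell, so their vertices are distinct, and those in $V'$ are pairwise nonadjacent. We obtain an independent set of size at least $\alpha(G)-4b-\varepsilon_0N/2=\alpha(G)-\varepsilon_0N$.

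All parameters are constants, so only finitely many different projectors occur. ∎

### 7.5 Proof of Lemma 11

By Chebyshev's inequality and (3), the guard of $\Lambda$ has relative rank at most $\lambda^{-1}\prod_{r\text{ meets }\Lambda}(1-p_r)$. It is adjacent to the reactions meeting $\Lambda$ and to at most $2\Delta$ guards. A reaction is adjacent to at most $\Delta$ guards, and these are adjacent to one another.

Put $\delta=1/q$ and $\beta=1/(4C)$. Take $q$ so large that
$$1+\delta\le(1+\beta)(1-4\lambda\Delta C/q).$$
We show by induction on $|S|$ that $Z(S\cup i)\ge(1-x)Z(S)>0$ for $i\notin S$, where

- $x=1/(8\Delta)$ if $i$ is a guard;
- $x=2p_r$ if $i$ is a reaction $r$;
- $x=(1+\beta)p_r$ if $i$ is a reaction $r$ and $S$ contains no guard adjacent to it.

We use the identity $Z(S\cup i)=Z(S)-(1+\delta)p_iZ(S\setminus\Gamma(i))$. The ratio $Z(S\setminus\Gamma(i))/Z(S)$ is bounded by deleting the neighbours one at a time and applying the induction hypothesis.

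For a reaction, the adjacent reactions contribute a factor at most $(1-4\lambda\Delta C/q)^{-1}$, by (4). The adjacent guards, if any, contribute at most $8/7$. This gives the second and third claims.

For the guard of $\Lambda$, delete the adjacent guards first. They contribute at most $4/3$. No remaining guard is adjacent to a reaction meeting $\Lambda$, so the third claim applies to all these reactions. Consequently
$$(1+\delta)p_i\frac{Z(S\setminus\Gamma(i))}{Z(S)}\le\frac{4(1+\delta)}{3\lambda}\prod_{r\text{ meets }\Lambda}\frac{1-p_r}{1-(1+\beta)p_r}\le\frac{4(1+\delta)}{3\lambda}e^{2\beta C}\le\frac4\lambda=\frac1{8\Delta}.$$
This is the first claim. ∎

### 7.6 Proof of Lemma 12

The guards are diagonal, so they preserve the subspaces of Lemma 7. That lemma gives an inverse polynomial lower bound on the improper subspace.

Let $t$ have a bad cell $\Lambda$. Delete from a packing $M$, one at a time, the at most $\lambda q$ reactions meeting $\Lambda$. The resulting state $|t,M^\circ\rangle$ lies in the range of the guard of $\Lambda$. The amplitude $\psi(M)$ is a linear combination of $\psi(M^\circ)$ and at most $\lambda q$ of the differences in (5), with coefficients at most $\bar w^{\lambda q}$. Each of these quantities is used by $O(1)$ packings, because only $O(1)$ reactions meet $\Lambda$. Hence $\|\psi\|^2\le O(\bar w^{2\lambda q+2})\langle\psi,H\psi\rangle$ on this subspace.

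Now let all cells of $t$ be good. The guards vanish on its subspace, which proves (i). Write $\psi(M)=w(M)f(M)$. Since $w_r\ge1$, equation (5) gives $\langle\psi,H\psi\rangle\ge\mathcal E(f)/2$. The gap on this subspace is thus at least half the inverse relaxation time of the packings. By Lemma 5, statement (iii) follows from (ii) after enlarging $T$.

The complete packing of $I$ has weight $W^{2\sum|U_\Lambda|^2}\prod_{v\in I}f_v^2$, as Definition 4 requires. For an edge of $\mathcal I$ that adds $v$, delete the idle reactions in the cells at $v$ and add the reaction of $v$.

For an incomplete $M$, take the first cell $\Lambda$ for which $U_\Lambda$ is not a part. Delete the at most $2\lambda$ reactions meeting $\Lambda$. Add their other parts as idle reactions, and add the idle reaction $U_\Lambda$. The result $d(M)$ is heavier by a factor at least $W^2K^{-4\lambda}$.

Each path changes only reactions within a bounded distance of one cell. So it has length $O(1)$, the weights along it vary by a factor $\bar w^{O(1)}$, and each packing lies on $O(N)$ paths. The left side of (1) is at most $O(N)K^{4\lambda}W^{-2}\pi(z)$, and a polynomially large $W$ suffices. ∎

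### 7.7 Proof of Lemma 13

We construct landscapes $\Omega,X_1,X_2,X_3,\mathcal I$, each a $(T,\eta)$-core of the next with $T$ polynomial. Both claims then follow from Lemma 5. The integers $R,J,J',J''$ below are polynomially large and are chosen in this order.

**Step 1: a slope towards $a$.** Put $u(x)=1$ for $x\in\Omega$, and $u(x)=(1-1/\ell)^{2|x\oplus a|}$ otherwise, where $|\cdot|$ is the Hamming weight. Then $1/16\le u\le1$. Let $X_1$ be the cube $\{0,1\}^\ell$ with weights $u^R$.

For $x\notin\Omega$, let $d(x)$ correct the first bit in which $x$ differs from $a$. This multiplies the weight by at least $e^{2R/\ell}$. All paths are single edges, and (1) holds once $\ell e^{-2R/\ell}\le\eta$.

**Step 2: copies.** Let $X_2$ consist of the sequences $(x_1,\dots,x_R)$ of strings, adjacent when they differ in one bit, with weights
$$\prod_{j}u(x_j)\cdot J^{-2\sum_j|x_j\oplus x_{j+1}|},\qquad J\ge\ell .$$
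Call the sum in the exponent the *length* of the sequence. The constant sequences form a copy of $X_1$. An edge of $X_1$ is realised by flipping the bit in each copy in turn. The weight stays at least $J^{-2}$ times the load, and each sequence lies on at most $\ell$ such paths.

For a nonconstant sequence we use a shift similar to the reptation move of [4]. Let $j$ be the first index maximising $u(x_j)$. Assume that $x_1,\dots,x_j$ are not all equal. If they are, use the mirror image of what follows. Let $s<j$ be the size of the initial run of equal strings.

A *shift* changes position $i$, bit by bit, into the content of position $i+1$, for $i=1,\dots,j-1$ in turn. It thus deletes the first entry and duplicates $x_j$. The path consists of $s$ shifts and has at most $R^2\ell$ edges. It has two properties.

First, a completed shift does not decrease $\prod u$. During a shift, the multiset of entries differs in one element from that at the start of the shift. So $\prod u$ stays at least $1/16$ of its initial value.

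Second, while a position $i\ge2$ changes, it moves along a shortest path from its left neighbour to its right neighbour, so the length is unchanged. Position $1$ changes only in the last shift, and each of its flips lowers the length by one.

Consequently, if the path from $\mathbf x$ passes through $z$, and the first entry of $z$ differs from $x_1$ in $h$ bits, then
$$\pi(\mathbf x)\le16J^{-2h}\pi(z).$$
The sequence $\mathbf x$ is determined by $z$, $x_1$, the direction, $j$, $s$, the number of the current shift and the current position. Summing over $x_1$ bounds the load of these paths through $z$ by
$$32R^4(1+J^{-2})^\ell\,\pi(z)\le64R^4\pi(z).$$
At the end of a path we have $h\ge1$. So the left side of (1) is at most $32R^2\bigl((1+J^{-2})^\ell-1\bigr)\pi(z)$, which is at most $\eta\pi(z)$ for large $J$.

**Step 3: local factors.** Append to the scanner $\ell$ steps that leave its state unchanged. For each copy and each step, introduce a variable holding the state after that step. Let $X_3$ be the set of assignments to all bits and state variables, adjacent when they differ in one variable. The weight is the square of the product of the following factors, each of which equals $1$ when its condition fails:

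- $1/J$ for each bit on which two consecutive copies differ;
- $1-1/\ell$ for each $i,j$ such that bit $i$ of $x_j$ differs from $a_i$ and copy $j$ is in a rejecting state after the $i$th appended step;
- $1/J'$ for each step that violates the transition rule.

The assignments without violations form a copy of $X_2$. For any other assignment, take the first copy with a violation and its last violated step. Recompute the states from there on, in order. The number of violations never rises, and it finally drops by one. The other factors change the weight by a factor at most $16$.

The starting assignment is determined by any point of the path together with the copy, the step and the old state at that step. There are at most $c_0R(L+\ell)$ such triples. So the load is polynomially bounded, and (1) holds for large $J'$.

For an edge of $X_2$, flip the bit and recompute the states of its copy in order. There are at most $c_0+1$ violations at any time, and each assignment lies on at most $R\ell$ such paths. This load is also polynomially bounded.

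**Step 4: independent sets.** Each factor of $X_3$ involves $O(1)$ variables, and each variable occurs in $O(1)$ factors. We use the conflict graph of [11]. A vertex of $G$ is a factor together with an assignment to its variables, and $f_v$ is $J''$ times the value of that factor. Two vertices are adjacent if they disagree on a variable. All degrees lie between $1$ and a constant.

The independent sets with a vertex for every factor form a copy of $X_3$. An edge of $X_3$ is realised by deleting and adding the $O(1)$ vertices that involve the changed variable. The weights along this path vary by a polynomial factor, and each independent set lies on $O(N)$ such paths.

To any other independent set, add a consistent vertex for the first missing factor. This multiplies the weight by at least $(J''/\max(J,J'))^2$, and each set has at most $N$ preimages. So (1) holds for large $J''$. ∎

### 7.8 Proof of Lemma 14

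The proof uses punctured programs [19]. Authenticating the vertices of a graph and cutting it at a hidden place follows [6]. The hybrid argument over all inputs is as in [8].

By the Goldreich–Goldwasser–Micali construction (see [19]), Assumption C(b) provides a subexponentially secure puncturable pseudorandom function. For any input, one can produce a key that evaluates the function everywhere else, while the value at that input remains pseudorandom.

**The program.** Let $\mathbb G=\mathbb Z_Q^{\nu+1}$ and $A\in\mathbb Z_Q^{(\nu+1)\times m}$. Let $F:\mathbb G\to\{0,1\}^\kappa$ be such a function with a random key, where $\kappa$ is a sufficiently large polynomial in $\nu$.

The program $\mathcal P$ takes $c\in\mathbb G$, a tag $t$, a string $g\in\{0,1\}^m$ and a sign. It rejects unless $t=F(c)$. Otherwise it returns $F(c')$, where $c'=c\pm Ag$. Call $y=(c,F(c))$ a *name*.

From $A$ and an obfuscation of $\mathcal P$ we obtain three circuits: $V$ recognises names, and $T_\pm$ maps the name of $c$ and the string $g$ to the name of $c\pm Ag$. We take their fan-in and fan-out to be at most two.

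**The set $\Omega$.** A string has fields for $y$, $y'$, $g$ and the gate values of $V(y)$, $V(y')$, $T_+(y,g)$ and $T_-(y',g)$. Order the fields in two ways:
$$y,\ V(y),\ g,\ T_+,\ y',\ V(y'),\ T_-\qquad\text{and}\qquad y',\ V(y'),\ g,\ T_-,\ y,\ V(y),\ T_+ .$$
Each pair $(c,g)$ defines a full string, in which $y$ and $y'$ are the names of $c$ and $c+Ag$ and all gate values are correct. In either order, each bit after $g$ is a prescribed function of at most two earlier bits.

Let $\Omega$ consist of the strings obtained from a full string by setting to zero a final segment of the bits after $g$, in either order. A scanner recognises $\Omega$. For each order, it checks that the first computation of $V$ is correct and accepting. It then checks that the bits after $g$ are correct up to some point and zero afterwards.

Let $\iota_1(c,g)$ and $\iota_2(c,g)$ be the strings in which all bits after $g$ are zero, in the first and second order respectively. Put $a=\iota_1(0,0)$. The truncations of a full string form a path of length at most $2\ell$ from $\iota_1(c,g)$ to $\iota_2(c,g)$. These paths cover $\Omega$, and each string lies on at most two of them. In particular, the strings $\iota_1(c,g)$ make up at least a fraction $1/(3\ell)$ of $\Omega$.

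**Relaxation for uniform $A$.** For a nontrivial character $\chi$ of $\mathbb G$, the mean over $A$ of $|\mathbb E_g\chi(Ag)|^2$ is $2^{-m}=|\mathbb G|^{-2}$. So, except with probability $4/|\mathbb G|$, all these averages have modulus at most $1/2$. Assume that this holds.

Given $f$ on $\Omega$, put $f_i=f\circ\iota_i$, and subtract a constant so that $f_1$ has mean zero. On functions of $(c,g)$, let $E_1$ average with $c$ fixed and let $E_2$ average with $c+Ag$ fixed. Norms refer to counting measure.

The character bound gives $\|E_2E_1f_1\|\le\|f_1\|/2$. The paths give $\|f_1-f_2\|^2=O(\ell)\,\mathcal E(f)$. With the first name fixed, the strings $\iota_i$ form a cube in $g$, so $\|f_i-E_if_i\|^2\le\mathcal E(f)$. Therefore
$$\tfrac12\|f_1\|\le\|f_1-E_2E_1f_1\|\le\|f_1-f_2\|+\|f_2-E_2f_2\|+\|f_1-E_1f_1\|=O\bigl(\sqrt{\ell\,\mathcal E(f)}\bigr).$$
Using the paths again, $\sum_\Omega|f|^2\le O(\ell)\|f_1\|^2+O(\ell^2)\,\mathcal E(f)$. Thus $\tau(\Omega)=O(\ell^2)$.

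**A preparation algorithm finds distant names.** Suppose that the algorithm of the lemma exists. Run it with this bound on $\tau$, and with its polynomial time limit, whatever the matrix $A$.

Apply the following test, which uses the key of $F$. Measure whether the output is of the form $\iota_1(c,g)$. If it is, erase everything except $c$ and $g$, and measure whether $c$ is in the uniform superposition $|+\rangle$. Let $\alpha_1$ be the probability of passing both measurements. Let $\alpha_2$ be the probability of passing only the first. For uniform $A$ we have, up to negligible terms,
$$\alpha_1\ge\frac1{3\ell}-\frac1{100\ell},\qquad\alpha_2\le\frac1{100\ell}.$$
The whole experiment is efficient given $A$. By Assumption C(a), the same bounds hold when $A$ is a learning-with-errors matrix, which we assume from now on.

Put $s=(-s_0,1)$, and let $\|s\cdot c\|$ be the distance from $s\cdot c$ to $0$ in $\mathbb Z_Q$. Call $c$ *distant* if $\|s\cdot c\|\ge Q/4$. At least half of $\mathbb G$ is distant. Hence the projector onto distant $c$ is at least $\tfrac14|+\rangle\langle+|-(1-|+\rangle\langle+|)$.

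Measuring the algorithm's output in the standard basis therefore yields a distant name with probability at least $\alpha_1/4-\alpha_2\ge1/(20\ell)$. This procedure uses only $A$, $F(0)$ and the obfuscated program.

**Distant names cannot be found.** Say that an adversary with these three inputs *wins* if it outputs $(c,t)$, with $c$ distant, that the given program accepts for $g=0$. We change the program in stages, padding all versions to a common size.

Put $\beta(c)=\lfloor\|s\cdot c\|/(mB)\rfloor$. The entries of $s^TA$ lie in $[-B,B]$, so $|\beta(c)-\beta(c')|\le1$. Let $\kappa_0=\lfloor\log_2(Q/(8mB))\rfloor=\nu^{\Omega(1)}$. Choose $j$ uniformly in $\{1,\dots,2^{\kappa_0}\}$, and identify this set with the seeds of length $\kappa_0$. Then $\beta(0)<j<\beta(c)$ for every distant $c$. Write $\mathrm{PRG}$ for the generator.

1. Let the program also reject if $\beta(c)$ or $\beta(c')$ is a seed that $\mathrm{PRG}$ maps to a fixed uniform string. Except with probability $2^{-\kappa_0}$ there is no such seed, and the function is unchanged.

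2. Replace that string by $\mathrm{PRG}(j)$. By injectivity, the program is now equivalent to one whose added rule rejects exactly when $\beta(c)=j$ or $\beta(c')=j$. Pass to that program.

3. Choose a uniform $r\in\{0,1\}^\kappa$. Replace $F(c)$ by $F(c)\oplus r$ for all $c$ with $\beta(c)>j$, one input at a time in lexicographic order. At each input, puncture the key and store the value separately. Replace the value by a uniform string, whose distribution is unchanged by adding $r$, and then undo the replacement and the puncturing. The total advantage is at most $|\mathbb G|\,2^{-\kappa^{\Omega(1)}}$, which is negligible for our choice of $\kappa$.

4. On inputs with $\beta(c)>j$ that pass the added rule, test $\mathrm{PRG}(t\oplus F(c))=\mathrm{PRG}(r)$ and return $t\oplus F(c)\oplus F(c')$, using the original $F$. Such inputs also have $\beta(c')>j$, and $\mathrm{PRG}$ is injective. So the function is unchanged.

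5. The program now depends on $r$ only through $\mathrm{PRG}(r)$. Replace this by a uniform string. Except with probability $2^{-\kappa}$, the program then rejects every distant input.

The value $F(0)$ is never altered, and winning can be checked efficiently given $s$. So each stage changes the winning probability negligibly, by the security of the obfuscator, the generator or the punctured function. The probability is negligible after stage 5, and hence also for the original program. This contradicts the bound $1/(20\ell)$. ∎
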